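\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
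\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\textbf{An eventually always law for the discrepancy of Kronecker sequences}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how small the discrepancy of a typical Kronecker sequence can be along a subsequence of times. Let $\Delta_N(\alpha)$ be the unnormalized box discrepancy of $\alpha,2\alpha,\dots,N\alpha$ in the $d$-dimensional torus. For every $d\geq2$ and almost every $\alpha$, we prove that the lower limit of $\Delta_N(\alpha)/(\log N)^d$ is positive and finite. This answers the metric part of a question of Dolgopyat and Fayad, and is a counterpart of Beck's theorem on the upper limit. The lower bound comes from an eventually always hitting theorem on the space of lattices, and the upper bound from an entropy argument.
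\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $\T^d=\R^d/\Z^d$, identified with $[0,1)^d$, and let $\alpha\in\T^d$. The \emph{discrepancy} of the orbit segment $\alpha,2\alpha,\dots,N\alpha$ is
\[
\Delta_N(\alpha):=\sup_I\Big|\#\{1\leq n\leq N: n\alpha\in I\}-N\operatorname{vol}(I)\Big|,
\]
where $I$ runs over the boxes $\prod_i[u_i,v_i)\subset[0,1)^d$. For a typical $\alpha$ the largest values of $\Delta_N(\alpha)$ are well understood. If $g$ is positive and increasing, then
\begin{equation}\label{beck}
\sum_n\frac1{g(n)}<\infty\quad\iff\quad \Delta_N(\alpha)\ll_\alpha(\log N)^d\,g(\log\log N)\ \text{ for a.e. }\alpha .
\end{equation}
This was proved by Khintchine \cite{Kh} for $d=1$ and, seventy years later, by Beck \cite{Be} for all $d$. See \cite{DF2} for a limit law for random boxes, \cite{CT} for a smooth variant of the discrepancy, and \cite{DF1} for a survey.

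Our subject is the smallest values of $\Delta_N(\alpha)$. For $d=1$ and irrational $\alpha$, the discrepancy stays bounded as $N$ runs through the denominators of the convergents of $\alpha$. Dolgopyat and Fayad \cite[\S3.1, Question 8]{DF1} asked for the higher-dimensional counterpart, both for almost every $\alpha$ and for every $\alpha$. We consider the first part of their question:
\begin{quote}
For $d\geq2$ and almost every $\alpha\in\T^d$, what is the correct normalization $a_N$ in $\liminf_{N\to\infty}\Delta_N(\alpha)/a_N$?
\end{quote}
(They take the supremum without absolute values. This changes it by a bounded factor, since the complement of a box is a union of at most $2d$ boxes.)

The lower bounds we know of that hold at all large times are those valid for arbitrary sets of $N$ points. These include Roth's bound $(\log N)^{(d-1)/2}$ \cite{Ro} and its improvements in \cite{Sc2,BLV}. No bound of this kind can exceed $(\log N)^{d-1}$, because of Hammersley's point sets. In the other direction, \eqref{beck} gives $(\log N)^d(\log\log N)^{1+\varepsilon}$. We show that the answer is $a_N=(\log N)^d$.

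\begin{Theorem}\label{main}
For every $d\geq2$ there is $c_d>0$ such that for almost every $\alpha\in\T^d$,
\[
c_d\ \leq\ \liminf_{N\to\infty}\frac{\Delta_N(\alpha)}{(\log N)^d}\ <\ \infty .
\]
\end{Theorem}

Together with \eqref{beck}, this has the following consequence.

\begin{Corollary}
Let $d\geq2$. The set of $\alpha$ such that $\Delta_N(\alpha)\geq a_N$ for all but finitely many $N$ has full measure if $\limsup a_N/(\log N)^d<c_d$, and zero measure if $a_N/(\log N)^d\to\infty$. Moreover, $\log\Delta_N(\alpha)/\log\log N\to d$ for almost every $\alpha$.
\end{Corollary}

For $d=1$ the last ratio has lower limit $0$ and upper limit $1$ almost surely.

\subsection{The main technical result}

For $k\in\Z^d$ put $\Pi(k):=|k_1\cdots k_d|$, and let $\|\cdot\|$ be the distance to the nearest integer. Large discrepancy is caused by \emph{resonances}, that is, by vectors $k$ for which $\Pi(k)\|k\cdot\alpha\|$ is small. These correspond to visits of a higher rank diagonal orbit to a shrinking target in the space of lattices. However, a resonance has little effect at time $N$ if $\|Nk\cdot\alpha\|$ is small, and a single $N$ can suppress many resonances. Our main technical result says that, eventually always, many of them survive.

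\begin{Theorem}\label{tech}
For every $d\geq2$ there is $\kappa>0$ such that the following holds for almost every $\alpha$ and all large $N$. Let $\ell$ be the power of two with $2^\ell\leq N<2^{2\ell}$. Then there are at least $\kappa\ell$ vectors $(\theta,k)\in(0,\frac14]\times\N^d$, with $\theta\equiv k\cdot\alpha\bmod1$, such that
\begin{itemize}
\item[\rm(i)] $\ell^{1-d}\leq\theta\,\Pi(k)\leq2^{d+1}\ell^{1-d}$;
\item[\rm(ii)] $\|N\theta\|\geq\kappa$;
\item[\rm(iii)] any two of the vectors differ by a factor of at least $8$ in each of the $d+1$ coordinates.
\end{itemize}
\end{Theorem}

The formulation follows, and the proof loosely resembles, the approach of Kleinbock, Konstantoulas and Richter \cite{KKR} to the eventually always hitting sets of Kelmer \cite{Ke}; see also \cite{HKKP}. In \cite{KKR}, an orbit segment is cut into blocks, and the probability of failure is estimated by a product with one factor for each block. Short-range interactions are discarded, and the remaining near independence is used in a second moment argument along a lacunary sequence.

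The theorems of \cite{KKR} do not apply here, since time is $d$-dimensional and condition (ii) is not monotone in $N$. We use a lacunary second moment argument for (i) and (iii). For (ii) we prove a product estimate over blocks which is strong enough to be summed over every $N$.

\subsection{The lower bound}

A Riesz product converts the vectors of Theorem~\ref{tech} into a box with large discrepancy.

\begin{Theorem}\label{lower}
For every $d\geq2$ there is $c_d>0$ such that, for almost every $\alpha$, one has $\Delta_N(\alpha)\geq c_d(\log N)^d$ for all but finitely many $N$.
\end{Theorem}

Thus every long initial segment of a typical Kronecker sequence is worse than a Hammersley set of the same size, by a factor of order at least $\log N$.

\subsection{The upper bound}

Resonances much stronger than those in Theorem~\ref{tech} are sparse, and most of them can be suppressed simultaneously by choosing $N$ well. Weaker ones are too numerous for this, and bounding them in absolute value costs a factor $\log\log N$. We prove that they cancel, uniformly over all boxes and times.

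\begin{Theorem}\label{upper}
For every $d\geq2$ one has
\[
\int_{\T^d}\liminf_{N\to\infty}\frac{\Delta_N(\alpha)}{(\log N)^d}\,d\alpha<\infty .
\]
\end{Theorem}

Theorem~\ref{main} follows from Theorems~\ref{lower} and~\ref{upper}.

\begin{Remark}
Several other ideas are borrowed. The analysis of resonances goes back to Beck \cite{Be}, and their treatment through a higher rank action appears in \cite{DF2}. Multiple equidistribution was applied to uniform multiplicative approximation in \cite{BFK}. Riesz products were brought into discrepancy theory by Hal\'asz \cite{Ha}, and our dyadic decomposition is in the spirit of Skriganov \cite{Sk}. The telescoping of entropy over scales in Section~\ref{secent} resembles Tao's entropy decrement argument \cite{Ta}, and was suggested by the entropy theory of higher rank actions \cite{EK}. Randomly shifted dyadic grids are a standard device of harmonic analysis.
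\end{Remark}

\section{General properties of discrepancy and resonances}

From now on $d\geq2$ is fixed, and implied constants depend only on $d$ unless indicated otherwise. We regard $\alpha$ as a uniform random point of $\T^d$. The letter $\ell$ denotes a sufficiently large power of two. We write $e(y)=e^{2\pi iy}$, $\sigma(t)=t_1+\dots+t_d$, and $|\cdot|$ for the supremum norm.

\subsection{Reduction to a sawtooth sum}

Let $B(y):=\frac12-\{y\}$ and
\[
F_N(x)=F_N(\alpha,x):=\sum_{n=1}^N\prod_{i=1}^dB(n\alpha_i+x_i),\qquad x\in\T^d .
\]
The Fourier series of $B$ is $\sum_{k\neq0}e(ky)/(2\pi ik)$. Hence, if $\Pi(k)\neq0$ and $k\cdot\alpha\notin\Z$,
\begin{equation}\label{coef}
|\widehat F_N(k)|\asymp\frac{\|Nk\cdot\alpha\|}{\Pi(k)\|k\cdot\alpha\|}.
\end{equation}

\begin{Lemma}\label{saw}
For all $\alpha$ one has $\sup_x|F_N|\ll\Delta_N(\alpha)$. For almost all $\alpha$ one has
\[
\Delta_N(\alpha)\leq2^d\sup_x|F_N|+o\big((\log N)^d\big).
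\]
\end{Lemma}

\begin{proof}
For arcs $I_1,\dots,I_d\subset\T$ we have the identity
\begin{equation}\label{expand}
\prod_{i=1}^d(1_{I_i}-|I_i|)=\sum_{\varnothing\neq J\subset\{1,\dots,d\}}(-1)^{d-|J|}\prod_{i\notin J}|I_i|\,\Big(\prod_{i\in J}1_{I_i}-\prod_{i\in J}|I_i|\Big).
\end{equation}
An arc is a union of at most two intervals of $[0,1)$, so the sum of \eqref{expand} over the orbit segment is $O(\Delta_N)$. Since $B(y)=\int_0^1(1_{[0,v)}(\{y\})-v)\,dv$, each value of $F_N$ is an average of such sums. This proves the first claim.

Conversely, $1_{[u,v)}(\{y\})-(v-u)=B(y-u)-B(y-v)$. Thus the orbit sum of the left side of \eqref{expand} is at most $2^d\sup|F_N|$ in modulus. On the right side, the terms with $|J|<d$ are controlled by discrepancies in dimension less than $d$. By \eqref{beck}, these are almost surely $O_\alpha((\log N)^{d-1}(\log\log N)^2)$.
\end{proof}

\subsection{Pairs of resonances}

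The following overlap estimates are of a classical kind; compare \cite{Har}.

\begin{Lemma}\label{pair}
Let $k,k'\in\Z^d\smallsetminus\{0\}$ and $\delta,\delta'>0$.
\begin{itemize}
\item[\rm(a)] If $k,k'$ are linearly independent, then $k\cdot\alpha$ and $k'\cdot\alpha$ are independent and uniform in $\T$.
\item[\rm(b)] If $k=ak^*$ and $k'=bk^*$, with $a,b\in\Z$ and $k^*\in\Z^d$, then for all $y,y'\in\R$,
\[
\PP\big(\|k\cdot\alpha+y\|\leq\delta,\ \|k'\cdot\alpha+y'\|\leq\delta'\big)\leq4\delta\delta'+2\delta'\gcd(a,b)/|b| .
\]
\item[\rm(c)] With probability at most $8\delta\delta'$ there are $k_0,k_0'\in\Z$ such that $(k_0,k)$ and $(k_0',k')$ are linearly independent, $|k_0+k\cdot\alpha|\leq\delta$ and $|k_0'+k'\cdot\alpha|\leq\delta'$.
\end{itemize}
\end{Lemma}

\begin{proof}
In (a), the map $\alpha\mapsto(k\cdot\alpha,k'\cdot\alpha)$ is a surjective homomorphism onto $\T^2$.

In (b), put $u=k^*\cdot\alpha$ and $g=\gcd(a,b)$. The second condition has probability at most $2\delta'$ and is invariant under $u\mapsto u+1/b$. Among the $|b|$ points $u+j/b$, at most $2\delta|b|+g$ satisfy the first condition. This gives the bound.

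In (c) we may assume, by (a), that $k,k'$ are as in (b). The conditions then take the form $|au+j|\leq\delta$ and $|bu+j'|\leq\delta'$ with integers $j,j'$ such that
\[
0<|bj-aj'|\leq|b|\delta+|a|\delta'.
\]
Each value of $bj-aj'$ is a multiple of $g$ and arises from $g$ pairs $(j,j')$ modulo $\Z(a,b)$. So $u$ lies in one of at most $2(|b|\delta+|a|\delta')$ arcs, each of length at most $2\min(\delta/|a|,\delta'/|b|)$.
\end{proof}

For $t\in\Z_{\geq0}^d$ and $s\geq0$ define
\begin{align*}
K_t&:=\{k\in\Z^d:2^{t_i-1}<|k_i|<2^{t_i+1}\text{ for all }i\},\\
V_{t,s}(\alpha)&:=\#\{k\in K_t:\|k\cdot\alpha\|\leq2^{1-\sigma(t)-s}\}.
\end{align*}

\begin{Lemma}\label{var}
Let $\cS\subset\Z_{\geq0}^d$ be finite, and let $y_t\in\T^d$ be arbitrary. Then the mean and the variance of $\sum_{t\in\cS}V_{t,s}(\alpha+y_t)$ are both $O(2^{-s}|\cS|)$.
\end{Lemma}

\begin{proof}
The bound on the mean follows from $|K_t|\ll2^{\sigma(t)}$. By Lemma~\ref{pair}(a), only collinear pairs contribute to the variance. By symmetry it suffices to consider $k=ak^*$ and $k'=bk^*$, with $k^*$ primitive and $1\leq|a|\leq b=\gcd(k')$.

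Each $k$ lies in at most $2^d$ of the sets $K_t$, and for these $2^{1-\sigma(t)-s}\ll|a|^{-d}$. With $\tau$ the divisor function,
\[
\sum_{1\leq|a|\leq b}\big(|a|^{-d}+\gcd(a,b)/b\big)\ll\tau(b).
\]
By Lemma~\ref{pair}(b), the variance is therefore
\[
\ll\sum_{t\in\cS}2^{-\sigma(t)-s}\sum_{k'\in K_t}\tau(\gcd(k'))\ll2^{-s}|\cS|\sum_{j\geq1}j^{-d},
\]
because $K_t$ contains $O(2^{\sigma(t)}j^{-d})$ vectors divisible by $j$.
\end{proof}

\section{Proof of the main technical result}

The proof has three steps. We first show that most blocks of times contain a visit to the target. We then bound the measure of the set $E_N$ of those $\alpha$ for which $N$ suppresses most of these visits. Finally we extract a separated family of visits.

\subsection{Independence of distant hits}

Let $\mathcal X$ be the space of unimodular lattices in $\R^{d+1}$, with its invariant probability measure. For $t\in\R^d$ put
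\begin{equation}\label{lattice}
\Lambda_t(\alpha):=\Big\{\big(2^{\sigma(t)}(k_0+k\cdot\alpha),\,2^{-t_1}k_1,\dots,2^{-t_d}k_d\big):(k_0,k)\in\Z^{d+1}\Big\}\in\mathcal X .
\end{equation}
We need the following special case of a theorem of Bj\"orklund and Gorodnik.

\begin{Theorem}[{\cite[Theorem 1.1]{BG}; see also \cite[\S2]{BFK}}]\label{BG}
For each $n\geq1$ there are $c>0$ and $q\in\N$ such that, for $f\in C_c^\infty(\mathcal X)$ and $t^1,\dots,t^n\in\R_{>0}^d$,
\[
\E\prod_{j=1}^nf(\Lambda_{t^j}(\alpha))=\Big(\int f\Big)^n+O_n\big(\|f\|_{C^q}^n\,e^{-cD}\big).
\]
Here $D$ is the minimum of all coordinates of the $t^j$ and all distances $|t^j-t^{j'}|$, $j\neq j'$.
\end{Theorem}

Define $r$ by $r^{d+1}=\ell^{1-d}$. Call $(k_0,k)$ a \emph{witness} for $\alpha$ at time $t$ if the corresponding vector in \eqref{lattice} lies in $[r,2r]^{d+1}$. A witness satisfies (i) of Theorem~\ref{tech} with $\theta=k_0+k\cdot\alpha$.

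We smooth the target as in \cite{KM}. The number of points of a random lattice in $[\frac43r,\frac53r]^{d+1}$ has mean $\asymp\ell^{1-d}$ by Siegel's formula. Its second moment is $O(\ell^{1-d})$ by Rogers' variance bound \cite{Rog,Sc1}, which applies since $d+1\geq3$. So the lattices meeting this cube form a set of measure $\asymp\ell^{1-d}$. Remove those with a nonzero vector shorter than $r^2$, a set of measure $O(\ell^{2-2d})$. Convolve the indicator of what remains with a fixed smooth probability density supported near the identity of $\mathrm{SL}_{d+1}(\R)$. This gives $f\in C_c^\infty(\mathcal X)$ with
\[
0\leq f\leq1,\qquad\|f\|_{C^q}\ll_q1,\qquad\varpi:=\int f\asymp\ell^{1-d},
\]
such that every lattice with $f>0$ meets $[\frac54r,\frac74r]^{d+1}$. Put $X_t:=f(\Lambda_t(\alpha))$. The \emph{mass} of a set of times is the sum of $X_t$ over that set.

Fix a negative power of two $\eta\leq1/(16d^2)$, and let $\cD:=\Z^d\cap[\eta\ell,2\ell]^d$.

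\begin{Lemma}\label{conc}
Let $\cS\subset\cD$. Let $\cE\subset\cD\times\cD$ be a symmetric set in which every $t$ has $O(\ell^{d-1})$ partners. Then, outside a set of measure $O(\ell^{-1/4})$,
\[
\sum_{t\in\cS}X_t=\varpi|\cS|+O(\ell^{3/4}),\qquad
\sum_{\substack{(t,t')\in\cE\\|t-t'|>2}}X_tX_{t'}\leq\varpi^2|\cE|+O(\ell^{3/4}).
\]
\end{Lemma}

\begin{proof}
Put $\lambda=(\log\ell)^2$. Call two times \emph{near} if their distance is at most $\lambda$, and \emph{far} otherwise. By Theorem~\ref{BG}, the product of the $X_t$ over $n\leq4$ pairwise far times in $\cD$ has mean $\varpi^n+O(\ell^{-10d})$. For near times we use $X_tX_{t'}\leq X_t$. It follows that the first sum has variance $O(\ell\lambda^d)$, and Chebyshev's inequality gives the first claim.

Let $\cE'$ be the set of far pairs in $\cE$, and let $Z=\sum_{\cE'}X_tX_{t'}$. Expand $\E Z^2$ as a sum over $(t,t'),(u,u')\in\cE'$, and delete the factor $X_u$ or $X_{u'}$ whenever its index is near $t$ or $t'$. There are three kinds of terms.
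\begin{itemize}
\item The terms with no deletion total at most $\varpi^4|\cE'|^2+O(1)$.
\item There are $O(\ell^{3d-2}\lambda^d)$ terms with one deletion, each $O(\varpi^3)$.
\item There are $O(\ell^{2d-1}\lambda^{2d})$ terms with two deletions, each $O(\varpi^2)$.
\end{itemize}
Since $\E Z=\varpi^2|\cE'|+O(\ell^{-8d})$, we get $\Var Z\ll\ell\lambda^{2d}$, and Chebyshev's inequality applies again.

It remains to treat the pairs with $2<|t-t'|\leq\lambda$. Suppose that witnesses at $t$ and $t'$ are proportional. By (i) the factor lies in $[\frac12,2]$, which forces $|t-t'|\leq2$. So for our pairs the witnesses are linearly independent. There are $O(r^d2^{\sigma(t)})$ candidates for $k$ at time $t$, and Lemma~\ref{pair}(c) gives $\E X_tX_{t'}\ll\ell^{2-2d}$. These pairs therefore contribute $O(\ell^{2-d}\lambda^d)$ in expectation, and Markov's inequality finishes the proof.
\end{proof}

Fix an integer $A\geq2/\eta$, depending only on $d$, so large that for all large $\ell$,
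\[
w:=\varpi A(\eta\ell)^{d-1}\geq16\cdot5^d/\eta .
\]
Note that $w\ll1$. For $1\leq i\leq d$ and integers $j$ with $\eta\ell\leq jA\leq2\ell-A$, define the \emph{block}
\[
\cD_{i,j}:=\{t\in\Z^d: jA\leq t_i<(j+1)A,\ \ \eta\ell\leq t_l<2\eta\ell\text{ for }l\neq i\}.
\]
Say that $t,t'$ \emph{conflict} if $|\sigma(t)-\sigma(t')|\leq3$, or if $|t_i-t_i'|\leq3$ for some $i$.

\begin{Proposition}\label{blocks}
For almost every $\alpha$ and all large powers of two $\ell$, the following hold.
\begin{itemize}
\item[\rm(a)] For each $i$, at most $\eta\ell/A$ of the blocks $\cD_{i,j}$ have mass less than $1$.
\item[\rm(b)] The sum of $X_tX_{t'}$ over all conflicting pairs in $\cD\times\cD$ is $O(\ell)$.
\end{itemize}
\end{Proposition}

\begin{proof}
The bound $\ell^{-1/4}$ is summable over powers of two. By the Borel--Cantelli lemma we may therefore use the conclusions of Lemma~\ref{conc} for boundedly many choices of $\cS$ and $\cE$ at each $\ell$. Note also that $\sum_{t':|t-t'|\leq2}X_tX_{t'}\leq5^dX_t$. Taking $\cS=\cD$, and for $\cE$ the set of conflicting pairs, we get (b).

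For (a), fix $i$. Let $W_j$ be the mass of $\cD_{i,j}$, and let $J\leq2\ell/A$ be the number of these blocks. Take for $\cS$ their union, and for $\cE$ the set of pairs lying in a common block. Then
\[
\sum_jW_j=Jw+o(\ell),\qquad\sum_jW_j^2\leq Jw^2+5^dJw+o(\ell).
\]
Hence $\sum_j(W_j-w)^2\leq5^dJw+o(\ell)$. The number of $j$ with $W_j<w/2$ is thus at most $4\cdot5^dJ/w+o(\ell)\leq\eta\ell/A$.
\end{proof}

\subsection{Estimates for the measure of $E_N$}

Let $2^\ell\leq N<2^{2\ell}$ and $\kappa_0:=2^{-2A-5}$. Call a time $t$ \emph{active} for $\alpha$ if some witness at $t$ satisfies $\|Nk\cdot\alpha\|>\kappa_0$. Call a block \emph{silent} if its mass is at least $1$ and its active times have mass at most $\frac13$. Define
\[
E_N:=\{\alpha\in[0,1)^d:\text{for each $i$, at most $2\eta\ell/A$ blocks $\cD_{i,j}$ are not silent}\}.
\]

\begin{Proposition}\label{EN}
One has $\PP(E_N)\ll N^{-d+1/2}$.
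\end{Proposition}

\begin{proof}
To $\alpha\in E_N$ attach the set of those $j$ for which some block $\cD_{i,j}$ is not silent. This set has at most $2d\eta\ell/A$ elements, and there are at most $2^{2\ell/A}\leq2^{\eta\ell}$ possibilities for it. Fix one possibility $\mathcal J$, and let $E$ be the corresponding part of $E_N$. Call $j$ \emph{good} if
\[
j\notin\mathcal J\quad\text{and}\quad3\eta\ell\leq jA\leq\log_2N-3d\eta\ell .
\]
There are at least $(\log_2N-7d\eta\ell)/A$ good indices. Put $\delta_j:=2^{-jA}/(8rN)$. We claim that for good $j$,
\begin{equation}\label{gap}
\text{no two points $\alpha,\alpha'\in E$ satisfy }\ \delta_{j+2}<|\alpha-\alpha'|\leq\delta_{j+1}.
\end{equation}

Suppose otherwise, and choose $i$ with $|\alpha_i-\alpha_i'|=|\alpha-\alpha'|$. For $t\in\cD_{i,j}$ we have $\Lambda_t(\alpha')=g\Lambda_t(\alpha)$, where $g$ is unipotent with off-diagonal entries $2^{\sigma(t)+t_l}(\alpha_l'-\alpha_l)$ in its first row. Their moduli are at most
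\[
2^{\sigma(t)}/(rN)\leq2^{A-d\eta\ell}/r,
\]
which is exponentially small in $\ell$. This has two consequences. First,
\[
\sum_{t\in\cD_{i,j}}|X_t(\alpha)-X_t(\alpha')|=o(1).
\]
Second, if $X_t(\alpha)>0$, then $\alpha$ and $\alpha'$ have a common witness at $t$.

The block is silent for both points, and $\frac13+\frac13+o(1)<1$. Hence it contains a time $t$ with $X_t(\alpha)>0$ which is active for neither point. A common witness at $t$ satisfies
\begin{equation}\label{small}
\|Nk\cdot(\alpha-\alpha')\|\leq2\kappa_0 .
\end{equation}
On the other hand, $r2^{jA}\leq k_i\leq r2^{(j+1)A}$ and $\sum_{l\neq i}k_l\leq dr2^{2\eta\ell}\leq k_i/2$. Therefore
\[
2\kappa_0=\tfrac12r2^{jA}N\delta_{j+2}<|Nk\cdot(\alpha-\alpha')|\leq2r2^{(j+1)A}N\delta_{j+1}=\tfrac14 .
\]
This contradicts \eqref{small} and proves \eqref{gap}.

Let $n_j$ be the least number of closed axis-parallel cubes of side $\delta_j$ needed to cover $E$. We have $n_0\delta_0^d\leq2^d$, and always $n_{j+1}\leq2^{Ad}n_j$. If $j$ is good, then by \eqref{gap} the part of $E$ in a cube of side $\delta_{j+1}$ fits in one cube of side $\delta_{j+2}$, so $n_{j+2}\leq n_{j+1}$. Thus $n_j\delta_j^d$ is non-increasing, and each good index contributes a factor $2^{-Ad}$. It follows that $\PP(E)\ll N^{-d}2^{7d^2\eta\ell}$. We sum over $\mathcal J$ and use $2^{8d^2\eta\ell}\leq N^{1/2}$.
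\end{proof}

\subsection{Proof of Theorem \ref{tech}}

Since $d\geq2$, Proposition~\ref{EN} gives $\sum_N\PP(E_N)<\infty$. So for almost every $\alpha$ and all large $N$ we have $\alpha\notin E_N$, and the conclusions of Proposition~\ref{blocks} hold. For some $i$, more than $\eta\ell/A$ blocks $\cD_{i,j}$ then have mass at least $1$ without being silent. Hence the active times in $\cD$ have mass at least $c\ell$, where $c=\eta/(3A)$. Let $C\ell$, with $C\geq1$, be the bound in Proposition~\ref{blocks}(b).

Put $p=c/(2C)$. Select each active $t\in\cD$ independently with probability $pX_t$, and then discard every selected time that conflicts with another selected time. The expected number of times that remain is at least $pc\ell-p^2C\ell=pc\ell/2$. So there are at least $pc\ell/2$ active times, no two of which conflict.

At each of them take a witness with $\|Nk\cdot\alpha\|>\kappa_0$, and put $\theta=k_0+k\cdot\alpha$. Then
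\[
r2^{t_i}\leq k_i\leq2r2^{t_i},\qquad r2^{-\sigma(t)}\leq\theta\leq2r2^{-\sigma(t)}\leq\tfrac14 .
\]
These inequalities give (i), and with the absence of conflicts they give (iii). The theorem follows with $\kappa=\min(\kappa_0,pc/2)$.\qed

\section{Riesz products and a proof of Theorem \ref{lower}}

Let $(\theta^j,k^j)$, $1\leq j\leq M$, be the vectors given by Theorem~\ref{tech}, ordered so that $k^j_1$ increases. Let $\phi_j$ be the argument of $\widehat F_N(k^j)$. For $0<a\leq\frac12$ consider the non-negative function
\[
G(x):=\prod_{j=1}^M\big(1+2a\cos(2\pi k^j\cdot x+\phi_j)\big).
\]
Expanding it gives one term for each $\epsilon\in\{0,\pm1\}^M$. This term has frequency $k_\epsilon=\sum_j\epsilon_jk^j$, and its coefficient has modulus $a^{\#\operatorname{supp}\epsilon}$. Put $\theta_\epsilon=\sum_j\epsilon_j\theta^j$.

Let $\epsilon\neq0$. By (iii), the modulus of each coordinate of $(\theta_\epsilon,k_\epsilon)$ is between $\frac67$ and $\frac87$ times that of its largest summand. In particular $\Pi(k_\epsilon)\neq0$ and $\|k_\epsilon\cdot\alpha\|=|\theta_\epsilon|$. It also follows that $\int G=1$.

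Suppose that $j<j'$ are the first and last indices in the support of $\epsilon$. Compare the coordinate $k_1$ with that of the $j'$-th vector, and all other coordinates with those of the $j$-th. By (i) and (iii),
\[
\Pi(k_\epsilon)\|k_\epsilon\cdot\alpha\|\gg8^{j'-j}\ell^{1-d}.
\]
There are $4\cdot3^{j'-j-1}$ such $\epsilon$. By \eqref{coef}, all terms whose support has at least two elements therefore contribute $O(a^2M\ell^{d-1})$ to $\int F_NG$. Since $\int F_N=0$, we obtain from \eqref{coef}, (i) and (ii) that
\[
\sup|F_N|\geq\int F_NG=2a\sum_j|\widehat F_N(k^j)|+O(a^2M\ell^{d-1})\geq(c'a\kappa-C'a^2)M\ell^{d-1},
\]
where $c',C'>0$ depend only on $d$. Take $a$ to be a small multiple of $\kappa$. As $M\geq\kappa\ell$ and $\ell\asymp\log N$, Lemma~\ref{saw} gives $\Delta_N(\alpha)\gg(\log N)^d$.\qed

\section{Strong resonances and a proof of Theorem \ref{upper}}

In this section we split $F_N$ into a non-resonant, an intermediate and a strongly resonant part. We estimate the first and the last. The estimate for the intermediate part is stated here and proved in Section~\ref{secent}.

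\subsection{A decomposition of $F_N$}

Fix a smooth even real function $\varphi$, supported in $(-2,2)$, with $\varphi=1$ on $[-1,1]$ and $\int\varphi=0$. Put
\[
h(y):=\big(\varphi(y)-\varphi(2y)\big)/y .
\]
Then $h$ is smooth and vanishes unless $\frac12<|y|<2$. Moreover $\int h=\int yh(y)\,dy=0$. So $h$ has first and second antiderivatives $h^{(-1)},h^{(-2)}$ supported in $[-2,2]$.

Write $\ell=2^m$ and $s_1=(d-1)m$. Let $\cP:=\{0,\dots,\ell\}^d$ and $\cT:=\{t\in\cP:\sigma(t)\leq\ell\}$. Define
\begin{align*}
w_{t,k,s}(\alpha)&:=\prod_{i=1}^dh(2^{-t_i}k_i)\sum_{k_0\in\Z}h\big(2^{\sigma(t)+s}(k_0+k\cdot\alpha)\big),\\
U_{t,s}(\alpha,x)&:=\sum_{k\in K_t}w_{t,k,s}(\alpha)e(k\cdot x),\qquad
S(\alpha,x):=\sum_{0\leq s<s_1}2^s\sum_{t\in\cT}U_{t,s}(\alpha,x).
\end{align*}
Note that $|U_{t,s}|\ll V_{t,s}$.

We continue to write $\theta=k_0+k\cdot\alpha$, and ignore the null set where $\theta=0$ for some $k\neq0$. Put $\varepsilon_0:=2^{d+1}\ell^{1-d}$. Let $\cR$ be the set of primitive $(k_0,k)\in\Z^{d+1}$ with
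\[
k_1>0,\qquad0<\Pi(k)\leq2^{\ell+d},\qquad\Pi(k)|\theta|\leq\varepsilon_0,
\]
and let
\[
T_N(\alpha):=\sum_{(k_0,k)\in\cR}\frac{\|N\theta\|}{\Pi(k)|\theta|}.
\]

\begin{Proposition}\label{decomp}
There is a function $Z(\alpha)\geq0$ with $\E Z\ll\ell^d$ such that, for all $N\leq2^\ell$,
\[
\sup_x|F_N(\alpha,x)|\ll Z(\alpha)+\sup_x|S(\alpha,x)|+T_N(\alpha).
\]
\end{Proposition}

\begin{proof}
Put $\omega_j(y)=(1+2^j\|y\|)^{-2}$ and
\[
Z_t(\alpha):=\#\{n\in\Z:|n|<2^{\sigma(t)},\ \|n\alpha_i\|\leq2^{-t_i}\text{ for all }i\}.
\]
Then $\E Z_t\ll1$, and we take $Z=\sum_{t\in\cP}Z_t$. We first note that, uniformly in $x$,
\begin{equation}\label{bohr}
\sum_{n\in\Z}(1+2^{-\sigma(t)}|n|)^{-2}\prod_i\omega_{t_i}(n\alpha_i+x_i)\ll Z_t .
\end{equation}
Indeed, partition $\Z\times\T^d$ into boxes with sides $2^{\sigma(t)},2^{-t_1},\dots,2^{-t_d}$. By taking differences, each box contains at most $Z_t$ of the points $(n,n\alpha+x)$. The suprema of the weight over the boxes have a bounded sum.

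For $j\geq0$ let $B_j(y):=(2\pi i)^{-1}2^{-j}\sum_{k\in\Z}h(2^{-j}k)e(ky)$. Poisson summation gives $|B_j|\ll\omega_j$. The sum $\sum_{j\leq\ell}B_j$ is the convolution of $B$ with $2^\ell\widehat\varphi(2^\ell\,\cdot)$, an even Schwartz kernel of integral one. Since $B(y)=\frac12-y+\lfloor y\rfloor$ and the kernel reproduces linear functions, this sum differs from $B$ by $O(\omega_\ell)$ at every point. Applying \eqref{bohr} with $t$ equal to $\ell$ times a basis vector, we get
\[
F_N(x)=\sum_{t\in\cP}\sum_{n=1}^N\prod_iB_{t_i}(n\alpha_i+x_i)+O(Z).
\]
By \eqref{bohr}, the terms with $\sigma(t)>\ell$ also total $O(Z)$.

For $t\in\cT$, write $\sigma=\sigma(t)$ and replace the cutoff $1_{[1,N]}(n)$ by
\[
\int_0^N2^{-\sigma}\widehat\varphi\big(2^{-\sigma}(n-u)\big)\,du .
\]
The two cutoffs differ by $O\big((1+2^{-\sigma}|n|)^{-2}+(1+2^{-\sigma}|n-N|)^{-2}\big)$. So the error is $O(Z_t)$, by \eqref{bohr} at $x$ and at $x+N\alpha$. Poisson summation in $n$ now gives
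\[
F_N(x)=\frac1{(2\pi i)^{d+1}}\sum_{t\in\cT}\sum_{k_0,k}\prod_ih(2^{-t_i}k_i)\,\frac{\varphi(2^{\sigma(t)}\theta)}{2^{\sigma(t)}\theta}\,\big(e(N\theta)-1\big)e(k\cdot x)+O(Z).
\]
We insert the identity
\[
\frac{\varphi(y)}y=\sum_{0\leq s<s_1}2^sh(2^sy)+\frac{\varphi(2^{s_1}y)}y .
\]
The sum over $s$ produces a constant multiple of $S(\alpha,x+N\alpha)-S(\alpha,x)$. The last term contributes
\[
\ll\sum\frac{\|N\theta\|}{\Pi(k)|\theta|},
\]
the sum being over all $(k_0,k)$ with $0<\Pi(k)\leq2^{\ell+d}$ and $\Pi(k)|\theta|\leq\varepsilon_0$. Each such vector is $j$ times an element of $\cR$ for some integer $j\neq0$, and its term is at most $|j|^{-d}$ times the term of that element. So this sum is $O(T_N)$.
\end{proof}

\subsection{Choosing the time}

\begin{Proposition}\label{top}
One has $\E\min_{2^{\ell-1}\leq N\leq2^\ell}T_N\ll\ell^d$.
\end{Proposition}

\begin{proof}
The sum of $1/\Pi(k)$ over $0<\Pi(k)\leq2^{\ell+d}$ is $O(\ell^d)$. It is $O(\ell^{d-1})$ if $\Pi(k)$ is further confined to a dyadic interval. As $\varepsilon_0<\frac12$, an element of $\cR$ is determined by $k$. Distinct elements of $\cR$ are linearly independent.

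Say that an element has \emph{level} $j\geq0$ if $2^{-j-1}\varepsilon_0<\Pi(k)|\theta|\leq2^{-j}\varepsilon_0$, and call $1/(\Pi(k)|\theta|)$ its \emph{weight}. The expected total weight of each level is $O(\ell^d)$. We divide $\cR$ into three classes.

The first class consists of the elements with $|\theta|<2^{3-\ell}$. Each contributes at most $2^\ell/\Pi(k)$ to $T_N$ for every $N\leq2^\ell$. The expected sum of these bounds is $O(\ell^d)$.

A remaining element of level $j$ belongs to the second class if there is another element $(k_0',k')\in\cR$, of some level $j'\geq j$, with $\big|\log_2|\theta'/\theta|\big|\leq j'+1$. This forces $|\log_2(\Pi(k')/\Pi(k))|\leq2j'+2$. By Lemma~\ref{pair}(c), the expected weight of this class is
\[
\ll\sum_{j\geq0}\sum_k\frac1{\Pi(k)}\sum_{j'\geq j}2^{-j'}\varepsilon_0\,(j'+1)\ell^{d-1}\ll\ell^d .
\]

List the other elements by increasing $|\theta|$, with values $\theta_1,\dots,\theta_M$ and levels $j_1,\dots,j_M$. Then $|\theta_1|\geq2^{3-\ell}$ and $|\theta_{i+1}/\theta_i|>2^{j_i+1}$. Put $y_0=2^{\ell-1}$, and let $y_i$ be the least real number $y\geq y_{i-1}$ with $y\theta_i\in\Z$. Summing a geometric series gives $0\leq y_M-y_i\leq2/|\theta_{i+1}|$ for $i<M$. Hence $N=\lfloor y_M\rfloor$ lies in $[2^{\ell-1},2^\ell]$, and
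\[
\|N\theta_i\|\leq2^{-j_i}+|\theta_i|\qquad(1\leq i\leq M).
\]
For this $N$ the third class contributes at most
\[
\sum_{j\geq0}2^{-j}\,(\text{total weight of level }j)+\sum_k\frac1{\Pi(k)},
\]
whose expectation is $O(\ell^d)$.
\end{proof}

The last ingredient is the following estimate.

\begin{Proposition}\label{middle}
One has $\E\sup_x|S(\alpha,x)|\ll\ell^d$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{upper}]
By Propositions~\ref{decomp}, \ref{top} and~\ref{middle}, the functions
\[
\ell^{-d}\min_{2^{\ell-1}\leq N\leq2^\ell}\ \sup_x|F_N(\alpha,x)|
\]
have bounded expectation as $\ell$ runs through the powers of two. By Fatou's lemma their lower limit is integrable. Now apply the second claim of Lemma~\ref{saw}.
\end{proof}

\section{Entropy and the intermediate resonances}\label{secent}

It remains to prove Proposition~\ref{middle}. We begin with an outline. For fixed $x$, the sum $S$ behaves like a martingale in the binary digits of $\alpha_1$, and also in those of $\alpha_2$. The difficulty is that the maximizing $x$ depends on $\alpha$. In a window of times of size $R$, however, all phases $e(k\cdot x)$ are described by one integer. We show that this integer carries little information about the relevant digits: the average information per digit is summable over dyadic $R$. One martingale alone would give a bound involving the square root of this information, which need not be summable. The two together give a linear bound.

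\subsection{Integers that encode the phases}

Put $\rho:=\ell^{d+1}$. Let $\Omega$ be the set of $\alpha$ such that no lattice $\Lambda_p(\alpha)$, $p\in\cP$, has a nonzero vector of Euclidean length less than $d/\rho$. Such a vector would have $k\neq0$, $|k_i|\leq2^{p_i}$ and $\|k\cdot\alpha\|\leq d2^{-\sigma(p)}/\rho$. Hence $\PP(\Omega^c)\ll\ell^d/\rho=1/\ell$.

By Lemma~\ref{var}, the $L^2$ norm of $\sup_x|S|$ is $O(\ell^d\log\ell)$. So the integral of $\sup_x|S|$ over $\Omega^c$ is $o(\ell^d)$. Since $S$ has mean zero in $x$, we also have
\[
\sup_x|S|\leq\sum_{\zeta^4=1}\sup_x\operatorname{Re}(\zeta S).
\]
Each supremum is attained up to an error $1$ by a measurable choice of $x$ from a countable dense set. It therefore suffices to prove that
\begin{equation}\label{goal}
|\E\,S(\alpha,x(\alpha))|\ll\ell^d
\end{equation}
uniformly over measurable maps $x\colon\T^d\to\T^d$ that vanish off $\Omega$. Fix such a map.

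We use the transference theorem of \cite{Ba}: in $\R^{d+1}$, the length of a shortest nonzero vector of a lattice times the covering radius of the dual lattice is at most $(d+1)/2$. The dual of $\Lambda_p(\alpha)$ consists of the vectors
\[
\big(2^{-\sigma(p)}n,\ 2^{p_1}(q_1-n\alpha_1),\dots,2^{p_d}(q_d-n\alpha_d)\big),\qquad(n,q)\in\Z^{d+1},
\]
and for $\alpha\in\Omega$ its covering radius is at most $\rho$. Thus we can measurably choose integers $n_p=n_p(\alpha)$, $p\in\cP$, with
\begin{equation}\label{np}
|n_p|\leq\rho2^{\sigma(p)},\qquad\|x_i-n_p\alpha_i\|\leq\rho2^{-p_i}\quad(1\leq i\leq d).
\end{equation}
Off $\Omega$ we take $n_p=0$, so that \eqref{np} holds everywhere.

\subsection{Summability of the information}

Write $\alpha=\gamma+\beta\bmod1$, where $\gamma$ and $\beta$ are independent and uniform in $[0,1)^d$. For $\iota\in\{1,2\}$, let $\epsilon^\iota_j\in\{\pm1\}$ encode the $j$-th binary digit of $\beta_\iota$. Let $\cF^\iota_j$ be the $\sigma$-algebra generated by $\gamma$, the $\beta_l$ with $l\neq\iota$, and $\epsilon^\iota_1,\dots,\epsilon^\iota_j$. Put
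\[
v_1=-v_2=(1,-1,0,\dots,0),\qquad\chi_\iota(p):=\sigma(p)+p_\iota ,
\]
so that $\sigma(v_\iota)=0$ and $\chi_\iota(v_\iota)=1$.

A \emph{scale} is a number $R\geq\ell^{1/d}$ of the form $8dR'$, with $R'$ a power of two. When $p$ and $p-Rv_\iota$ lie in $\cP$, define
\begin{align*}
Y_\iota(p,R)&:=n_p-n_{p-Rv_\iota},\\
H_\iota(p,R)&:=H\big(Y_\iota(p,R)\,\big|\,\cF^\iota_{\chi_\iota(p)}\big),\\
I_\iota(p,R)&:=H_\iota(p,R)-H\big(Y_\iota(p,R)\,\big|\,\cF^\iota_{\chi_\iota(p)+R}\big)\ \geq0 .
\end{align*}
Here $H(\cdot|\cdot)$ is conditional Shannon entropy, with natural logarithms.

\begin{Lemma}\label{info}
For $\iota=1,2$ one has
\[
\sum_{\text{\rm scales }R}\ \frac1R\sum_{p:\ p\pm Rv_\iota\in\cP}I_\iota(p,R)\ll\ell^d .
\]
\end{Lemma}

\begin{proof}
By symmetry take $\iota=1$, and drop it from the notation. Let $\alpha'$ be obtained from $\alpha$ by truncating $\beta_1$ after $\chi(p)$ digits. It is $\cF_{\chi(p)}$-measurable and uniform in $\T^d$. By \eqref{np}, $Y(p,R)$ belongs to the set of integers $n$ with
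\[
|n|\leq2\rho2^{\sigma(p)},\qquad\|n\alpha_1'\|\leq4\rho2^{R-p_1},\qquad\|n\alpha_l'\|\leq2\rho2^{-p_l}\quad(l\geq2).
\]
This set is determined by $\alpha'$ and has expected size $O(\rho^{d+1}2^R)$. Jensen's inequality gives $H(p,R)\ll R$. Therefore
\[
a(R):=\frac1R\sum_{p:\ p,\,p-Rv\in\cP}H(p,R)\quad\text{satisfies}\quad0\leq a(R)\ll\ell^d .
\]

If $p\pm Rv\in\cP$, then $Y(p+Rv,2R)=Y(p+Rv,R)+Y(p,R)$. Conditioning on $\cF_{\chi(p)+R}$ and using subadditivity of entropy, we get
\[
H(p+Rv,2R)\leq H(p+Rv,R)+H(p,R)-I(p,R).
\]
As $p$ varies, $p+Rv$ runs over exactly the points in the sum defining $a(2R)$. Hence $\sum_pI(p,R)\leq2R\big(a(R)-a(2R)\big)$, and the sum over scales telescopes.
\end{proof}

\subsection{The estimate in one window}

Fix $0\leq s<s_1$, and put
\begin{equation}\label{scale}
R':=2^{\lfloor(m+s)/d\rfloor},\qquad R:=8dR',\qquad\mu:=2^{-s}R^{d-1}.
\end{equation}
Then $R$ is a scale, $R\leq8d\ell$ and $\mu\asymp\ell/R$. Since $R'\geq\ell^{1/d}/2$, we have $s\leq R'$, and $2^{-R'}$ is smaller than any fixed negative power of $\ell$.

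Let $\cC$ be the set of $c\in\Z^d$ with all $c_l\geq3R$ and $\sigma(c)\leq\ell-3R$. For $c\in\cC$ define the window
\[
\cQ_c:=c+\{0,\dots,R'-1\}^d\subset\cT .
\]
Define $p^1$ by $p^1_2=c_2-R/2$ and $p^1_l=c_l+2R'$ for $l\neq2$. Define $p^2$ in the same way, with the coordinates $1$ and $2$ exchanged. Then $p^\iota\pm Rv_\iota\in\cP$. We abbreviate $Y_\iota=Y_\iota(p^\iota,R)$ and $I_\iota=I_\iota(p^\iota,R)$.

\begin{Lemma}\label{window}
For every $c\in\cC$,
\[
\Big|\E\sum_{t\in\cQ_c}U_{t,s}(\alpha,x(\alpha))\Big|\ll\mu\,(I_1+I_2+1)+R .
\]
\end{Lemma}

\begin{proof}
For $t\in\cQ_c$ and $p=p^1$, the definitions give
\begin{equation}\label{geom}
\begin{gathered}
t_l\leq p_l-R'\quad(l\neq2),\qquad t_2\leq p_2+R-R',\\
\sigma(t)-\sigma(p)\geq R/4,\qquad R/4\leq\chi_1(t)-\chi_1(p)\leq R/2 .
\end{gathered}
\end{equation}
The symmetric statements hold for $p^2$. Put $J_\iota:=\chi_\iota(p^\iota)+\{1,\dots,R\}$.

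\smallskip
\emph{Step 1: martingale differences.} Let $D^\iota_j:=\E(\cdot|\cF^\iota_j)-\E(\cdot|\cF^\iota_{j-1})$. The operators $D^1_i$ and $D^2_j$ act in different variables, so they commute. The smooth function $w_{t,k,s}$ has mean zero in each of $\beta_1$ and $\beta_2$. Hence
\[
w_{t,k,s}=\sum_{i,j\geq1}D^1_iD^2_jw_{t,k,s}.
\]

For a smooth function $g$ of one variable, the $j$-th dyadic martingale difference at a point equals $\pm2^{j-1}(\int_{L}g-\int_{L'}g)$. Here $L,L'$ are the halves of the dyadic interval of length $2^{1-j}$ containing the point. For either choice of $a\in\{1,-1\}$, this can be written as $2^{-aj}\int g^{(a)}\,d\nu$. The signed measure $\nu$ has total variation at most $2$ and depends only on $a$, $j$ and the point.

We apply this in both variables. Differentiating or integrating $w_{t,k,s}$ in $\beta_\iota$ produces the factor $(2^{\sigma(t)+s}k_\iota)^{\pm1}$, of modulus $\asymp2^{\pm(\chi_\iota(t)+s)}$. After both operations, the last $h$ in the definition of $w_{t,k,s}$ has become $h''$, $h$ or $h^{(-2)}$. All three are supported in $[-2,2]$. Put
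\[
u:=i-\chi_1(t)-s,\qquad u':=j-\chi_2(t)-s,
\]
and choose the two values of $a$ according to the signs of $u$ and $u'$. We obtain
\begin{equation}\label{haar}
\sum_{k\in K_t}|D^1_iD^2_jw_{t,k,s}|\ll2^{-|u|-|u'|}\int V_{t,s}(\gamma+y)\,d\nu_{t,i,j,\beta}(y),
\end{equation}
where $\nu_{t,i,j,\beta}$ is a probability measure on $\T^d$ that does not depend on $\gamma$.

Let $w^{ij}_{t,k}:=D^1_iD^2_jw_{t,k,s}$ if $|u|,|u'|\leq R'$, and $w^{ij}_{t,k}:=0$ otherwise. By \eqref{haar}, the omitted terms, summed over $t\in\cQ_c$ and $k\in K_t$, have total $L^1$ norm $O(R^d2^{-R'})=O(1)$. By \eqref{geom}, the terms that remain have $i\in J_1$ and $j\in J_2$. From now on $i$ and $j$ run over these sets.

\smallskip
\emph{Step 2: size of the coefficients.} Put
\[
M_{ij}:=\sum_{t\in\cQ_c}\sum_{k\in K_t}|w^{ij}_{t,k}|,\qquad\Sigma_i:=\sum_jM_{ij},\qquad\Sigma_j':=\sum_iM_{ij}.
\]
Bound these by \eqref{haar}, and group the terms according to $(u,u')$. For fixed $(u,u')$, the bound for $\Sigma_i$ or $\Sigma_j'$ involves $O(R^{d-1})$ times $t$, each once. The bound for $M_{ij}$ involves $O(R^{d-2})$ times, because $\chi_1$ and $\chi_2$ are linearly independent.

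Conditionally on $\beta$, each group is an average of sums of the kind considered in Lemma~\ref{var}, with $\gamma$ as the random variable. By Minkowski's inequality, $\Sigma_i$ and $\Sigma_j'$ thus have majorants with conditional mean $O(\mu)$ and conditional variance $O(\mu)$. The same holds for $M_{ij}$ with $\mu/R$ in place of $\mu$.

Choose $K\asymp\mu$ at least twice the bound on the conditional means. A majorant that exceeds $K$ is at most twice its deviation from its conditional mean. Therefore
\begin{equation}\label{size}
\E\,\Sigma_i^21_{\{\Sigma_i>K\}}\ll\mu,\qquad\E\,(\Sigma_j')^21_{\{\Sigma_j'>K\}}\ll\mu,\qquad\sum_{i,j}\E M_{ij}^2\ll R\mu+\mu^2 .
\end{equation}

\smallskip
\emph{Step 3: the phases.} Suppose that $w^{ij}_{t,k}\neq0$. Then $w_{t,k,s}$ is nonzero at a point obtained from $\alpha$ by changing the first two coordinates by at most $2^{1-i}$ and $2^{1-j}$. Hence $\|k\cdot\alpha\|\ll2^{R'-\sigma(t)}$. With $p=p^1$, \eqref{np} and \eqref{geom} give $\|n_pk\cdot\alpha\|\ll\rho2^{-R'}$. Also, modulo $1$,
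\[
x_l\equiv n_p\alpha_l+O(\rho2^{-p_l})\quad(l\neq2),\qquad x_2\equiv(n_p-Y_1)\alpha_2+O(\rho2^{-p_2-R}).
\]
Using \eqref{geom} again, and then arguing symmetrically with $p^2$, we find
\begin{equation}\label{phase}
e(k\cdot x)=e(-k_2Y_1\alpha_2)+O(\rho2^{-R'})=e(-k_1Y_2\alpha_1)+O(\rho2^{-R'}).
\end{equation}
Define
\[
A^1_{ij}:=\sum_{t,k}w^{ij}_{t,k}\,e(-k_2Y_1\alpha_2),\qquad A^2_{ij}:=\sum_{t,k}w^{ij}_{t,k}\,e(-k_1Y_2\alpha_1),\qquad g^\iota_i:=\sum_jA^\iota_{ij}.
\]
By Step 1, \eqref{size} and \eqref{phase},
\begin{equation}\label{replace}
\E\sum_{t\in\cQ_c}U_{t,s}(\alpha,x(\alpha))=\sum_i\E g^1_i+O(1),\qquad\sum_i\E|g^1_i-g^2_i|^2\ll1 .
\end{equation}

\smallskip
\emph{Step 4: the first martingale.} Let $\cG^\iota_n$ be generated by $\cF^\iota_n$ and $Y_\iota$, and let $b^\iota_n:=\E(\epsilon^\iota_n|\cG^\iota_{n-1})$. A random sign with mean $b$ has entropy at most $\log2-b^2/2$. By the chain rule and the symmetry of mutual information,
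\begin{equation}\label{pinsker}
I_\iota=\sum_{n\in J_\iota}\big(\log2-H(\epsilon^\iota_n|\cG^\iota_{n-1})\big)\geq\frac12\sum_{n\in J_\iota}\E(b^\iota_n)^2 .
\end{equation}

The function $\epsilon^1_iw^{ij}_{t,k}$ is $\cF^1_{i-1}$-measurable, and so is $\alpha_2$. Hence $\epsilon^1_ig^1_i$ is $\cG^1_{i-1}$-measurable, and $\E g^1_i=\E(b^1_i\epsilon^1_ig^1_i)$. By \eqref{pinsker} and the Cauchy--Schwarz inequality,
\begin{equation}\label{first}
\Big|\sum_i\E g^1_i\Big|\leq(2I_1)^{1/2}\Big(\sum_i\E|g^1_i|^2\Big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 5: the second martingale.} Write $\epsilon_j$ and $b_j$ for the digits and biases with $\iota=2$. As in Step 4, $a_{ij}:=\epsilon_jA^2_{ij}$ is $\cG^2_{j-1}$-measurable. It satisfies $|a_{ij}|\leq M_{ij}$, and
\[
g^2_i=\sum_j(\epsilon_j-b_j)a_{ij}+\sum_jb_ja_{ij}.
\]
The terms of the first sum are martingale differences for $(\cG^2_j)$. So its second moments, summed over $i$, are at most $\sum_{i,j}\E M_{ij}^2$.

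For the second sum we use the Cauchy--Schwarz inequality when $\Sigma_i\leq K$, and $|b_j|\leq1$ otherwise:
\begin{align*}
\sum_i\Big|\sum_jb_ja_{ij}\Big|^2
&\leq K\sum_j|b_j|^2\Sigma_j'+\sum_i\Sigma_i^21_{\{\Sigma_i>K\}}\\
&\leq K^2\sum_j|b_j|^2+\sum_j(\Sigma_j')^21_{\{\Sigma_j'>K\}}+\sum_i\Sigma_i^21_{\{\Sigma_i>K\}}.
\end{align*}
Taking expectations and using \eqref{size} and \eqref{pinsker}, we conclude that
\[
\sum_i\E|g^2_i|^2\ll\mu^2(I_2+1)+R\mu .
\]
By \eqref{replace}, the same bound holds with $g^1_i$ in place of $g^2_i$. So \eqref{first} is
\[
\ll\mu\sqrt{I_1(I_2+1)}+\sqrt{\mu I_1R}\ll\mu(I_1+I_2+1)+R,
\]
and the lemma follows from \eqref{replace}.
\end{proof}

\subsection{Proof of Proposition \ref{middle}}

Fix $s$, and let $R'$, $R$ and $\mu$ be as in \eqref{scale}. Every $t\in\cT$ lies in at most $(R')^d$ windows $\cQ_c$ with $c\in\cC$. It lies in exactly that many unless some $t_l<4R$ or $\sigma(t)>\ell-3R$. There are $O(R\ell^{d-1})$ exceptional $t$, and each satisfies $\E|U_{t,s}|\ll2^{-s}$. Averaging Lemma~\ref{window} over the windows gives
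\begin{align*}
2^s\Big|\E\sum_{t\in\cT}U_{t,s}(\alpha,x(\alpha))\Big|
&\ll R\ell^{d-1}+\frac{2^s}{R^d}\sum_{c\in\cC}\big(\mu(I_1+I_2+1)+R\big)\\
&\ll R\ell^{d-1}+\frac{\ell^d}R+\frac1R\sum_{\iota=1}^2\ \sum_{p:\ p\pm Rv_\iota\in\cP}I_\iota(p,R).
\end{align*}
Here we used $2^sR^{-d}=1/(\mu R)$, the relation $\mu\asymp\ell/R$, and the injectivity of $c\mapsto p^\iota$.

Now sum over $s$. Each scale occurs for at most $d$ values of $s$, and $R\leq8d\ell$. The first two terms form geometric series with sum $O(\ell^d)$. The third sums to $O(\ell^d)$ by Lemma~\ref{info}. This proves \eqref{goal}, and with it Proposition~\ref{middle} and Theorem~\ref{upper}.\qed

\section{Further directions and open questions}

Theorem~\ref{main} identifies the normalization but not the value of the lower limit.

\begin{Question}
Is $\liminf_N\Delta_N(\alpha)/(\log N)^d$ almost everywhere equal to a constant? If so, what is the constant?
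\end{Question}

We have not addressed the part of the question of Dolgopyat and Fayad that concerns every $\alpha$. Our lower bound uses the randomness of $\alpha$ twice, in Propositions~\ref{blocks} and~\ref{EN}.

\begin{Question}
For $d\geq2$, what is the Hausdorff dimension of the set of $\alpha\in\T^d$ for which $\liminf_N\Delta_N(\alpha)/(\log N)^d=0$?
\end{Question}

In \cite[\S3.1]{DF1} the same problem is posed for balls and for convex sets. The higher rank action used here comes from the product structure of boxes, so those cases appear to need a different argument.

\begin{thebibliography}{HKKP}\small

\bibitem[Ba]{Ba} W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993).

\bibitem[BFK]{BFK} P.~Bandi, R.~Fregoli and D.~Kleinbock, \emph{Submanifold-genericity of $\R^d$-actions and uniform multiplicative Diophantine approximation}, arXiv:2504.02258.

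\bibitem[Be]{Be} J.~Beck, \emph{Probabilistic Diophantine approximation, I. Kronecker sequences}, Ann. of Math. 140 (1994).

\bibitem[BLV]{BLV} D.~Bilyk, M.~Lacey and A.~Vagharshakyan, \emph{On the small ball inequality in all dimensions}, J. Funct. Anal. 254 (2008).

\bibitem[BG]{BG} M.~Bj\"orklund and A.~Gorodnik, \emph{Effective multiple equidistribution of translated measures}, Int. Math. Res. Not. (2023); arXiv:2105.05468.

\bibitem[CT]{CT} S.~Chow and N.~Technau, \emph{Smooth discrepancy and Littlewood's conjecture}, arXiv:2409.17006.

\bibitem[DF1]{DF1} D.~Dolgopyat and B.~Fayad, \emph{Limit theorems for toral translations}, Proc. Sympos. Pure Math. 89 (2015). Numbering as in arXiv:2006.11748.

\bibitem[DF2]{DF2} D.~Dolgopyat and B.~Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. IH\'ES 132 (2020).

\bibitem[EK]{EK} M.~Einsiedler and A.~Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups $G$}, Comm. Pure Appl. Math. 56 (2003).

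\bibitem[Ha]{Ha} G.~Hal\'asz, \emph{On Roth's method in the theory of irregularities of point distributions}, in: Recent Progress in Analytic Number Theory, Vol.~2, Academic Press, 1981.

\bibitem[Har]{Har} G.~Harman, \emph{Metric Number Theory}, Oxford University Press, 1998.

\bibitem[HKKP]{HKKP} M.~Holland, M.~Kirsebom, P.~Kunde and T.~Persson, \emph{Dichotomy results for eventually always hitting time statistics and almost sure growth of extremes}, arXiv:2109.06314.

\bibitem[Ke]{Ke} D.~Kelmer, \emph{Shrinking targets for discrete time flows on hyperbolic manifolds}, Geom. Funct. Anal. 27 (2017).

\bibitem[Kh]{Kh} A.~Khintchine, \emph{Ein Satz \"uber Kettenbr\"uche, mit arithmetischen Anwendungen}, Math. Z. 18 (1923).

\bibitem[KKR]{KKR} D.~Kleinbock, I.~Konstantoulas and F.~K.~Richter, \emph{Zero--one laws for eventually always hitting points in rapidly mixing systems}, arXiv preprint, first version April 2019.

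\bibitem[KM]{KM} D.~Kleinbock and G.~A.~Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[Rog]{Rog} C.~A.~Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955).

\bibitem[Ro]{Ro} K.~F.~Roth, \emph{On irregularities of distribution}, Mathematika 1 (1954).

\bibitem[Sc1]{Sc1} W.~M.~Schmidt, \emph{A metrical theorem in geometry of numbers}, Trans. Amer. Math. Soc. 95 (1960).

\bibitem[Sc2]{Sc2} W.~M.~Schmidt, \emph{Irregularities of distribution, VII}, Acta Arith. 21 (1972).

\bibitem[Sk]{Sk} M.~M.~Skriganov, \emph{Ergodic theory on $SL(n)$, Diophantine approximations and anomalies in the lattice point problem}, Invent. Math. 132 (1998).

\bibitem[Ta]{Ta} T.~Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\end{thebibliography}

\end{document}
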